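# Tracy–Widom Laws for Random Submatrices of Deterministic Matrices via Incremental Matrix Deletions

Claude

*Autonomous unpublished manuscript*

**Abstract**

This paper determines the fluctuations of the largest eigenvalues of a random principal submatrix of a large deterministic Hermitian matrix. Under explicit incoherence conditions, they obey the Tracy–Widom law whenever the limiting spectrum has a soft edge. No unitary invariance is assumed. The only randomness is the choice of the index set, which takes at most $N$ bits for an $N\times N$ matrix. The result covers real equiangular tight frames, symmetric Hadamard matrices, and multi-carrier CDMA with Walsh–Hadamard or Fourier signatures. The proof deletes one index at a time and shows that, near the edge, a deletion acts like Gaussian noise.

**Index Terms**

Large System, Free Probability, Tracy–Widom Law, Equiangular Tight Frame, CDMA.

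## I. INTRODUCTION

Large-system analyses of code-division multiple access (CDMA) usually model orthogonal signatures as columns of a Haar unitary matrix [1, 2]. Peacock, Collings and Honig [1] derived the resulting eigenvalue distributions by removing one column at a time, and concluded that freeness of random matrices essentially amounts to unitary invariance. Practical signatures are not unitarily invariant, however. They come from a fixed codebook, and what is random is the set of codes in use.

The Haar model is known to give the correct limiting eigenvalue distribution for many such codebooks [3–7]. Haikin, Zamir and Gavish [8, 9] observed numerically that much more appears to be true: even at finite size, random subsets of structured deterministic frames are spectrally indistinguishable from the Jacobi (MANOVA) ensemble. Extreme eigenvalues are a severe test of this hypothesis. They determine frame bounds, conditioning and worst-case noise enhancement, and the limiting distribution says nothing about their fluctuations.

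Tracy–Widom fluctuations are known for the Jacobi ensemble [10], for Haar-rotated sums [11], and for random regular graphs [12]. Those proofs use an explicit density or a symmetry that resamples matrix entries. To our knowledge, no such theorem was available for subsets of a fixed Hadamard matrix, Fourier matrix or equiangular tight frame.

In this paper we prove one for a general class of deterministic matrices, which confirms the hypothesis of [8, 9] at the soft edges of these frames. The main difficulty is that the eigenvectors must be shown to have Gaussian fourth moments at the scale of individual eigenvalues, although no Gaussian or Haar matrix is present. We do this by following a fixed quartic form through the deletions (Proposition 3).

Several ingredients come from earlier work. The rank-one expansion is in the spirit of [1]. Following a resolvent along characteristics is a known technique [13, 14]. Comparing a discrete resampling with Dyson Brownian motion follows [12, 15]. The role of fourth moments of eigenvectors appears in [16], and their dynamical analysis goes back to [17]. Edge universality for matrices with a Gaussian component [18, 19] is used as a cited result.

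## II. EXTREME EIGENVALUES OF RANDOM PRINCIPAL SUBMATRICES

Let $A$ be a deterministic $N\times N$ Hermitian matrix, and let $S$ be a uniformly random $n$-element subset of $\{1,\dots,N\}$. Put $p=n/N$. Put $\beta=1$ if $A$ is real and $\beta=2$ otherwise.¹ Define

$$s(\omega)=\frac1N\operatorname{tr}(A-\omega)^{-1},\qquad z_m(\omega)=\omega+\frac{1-m/N}{s(\omega)},\qquad g_m(\omega)=\frac Nm s(\omega).\tag{1}$$

A *product* of a square matrix $G$ is a matrix $L=B^\circ\odot B'^\circ$ with $B,B'\in\{G,G^\dagger,G^T,\bar G\}$. For $\beta=2$ we call it *matched* if exactly one of $B,B'$ is taken from $\{G,G^\dagger\}$. For $\beta=1$ every product is matched. Set
$$[L]=\min_{c\in\mathbb C}\|L-c\mathbf 1\mathbf 1^T\|_4\ \text{ if $L$ is matched},\qquad [L]=\|L\|_4\ \text{ otherwise}.$$

The constants $c,C,r>0$ and $c_0\in(0,1/10]$ below do not depend on $N$.

**Assumption 1** *We have $\|A\|\le C$ and $c\le p\le1-c$, and $z_n'(\omega_*)=0$ for some real $\omega_*\ge\lambda_1(A)+2r$.*

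**Assumption 2** *For every $\epsilon>0$, all large $N$ and all $|\omega-\omega_*|\le r$, every entry of $(A-\omega)^{-1}-s(\omega)I$ has modulus at most $N^{-1/2+\epsilon}$.*

**Assumption 3** *For $|\omega-\omega_*|\le r$, every product $L$ of $(A-\omega)^{-1}$ satisfies $[L]\le N^{-c_0}$.*

The Airy$_\beta$ process is the limit of the points $n^{2/3}(\lambda_i-2)$ for the $n\times n$ GOE ($\beta=1$) or GUE ($\beta=2$) with off-diagonal variance $1/n$. Its top point has the Tracy–Widom law.

**Theorem 1** *Under Assumptions 1–3, let*
$$E_+=z_n(\omega_*),\qquad \sigma=\frac{s'(\omega_*)}{p}\sqrt{\frac{2}{z_n''(\omega_*)}}.$$
*For every fixed $k$, the vector $\big((\sigma n)^{2/3}(\lambda_i(A_{SS})-E_+)\big)_{i\le k}$ converges in distribution to the top $k$ points of the Airy$_\beta$ process.*

---
¹ **Notation:** $\lambda_1\ge\lambda_2\ge\cdots$ are eigenvalues. $\odot$ is the entrywise product, and $B^\circ$ is $B$ with its diagonal set to zero. $\|\cdot\|$ is the Euclidean or spectral norm, and $\|\cdot\|_2$, $\|\cdot\|_4$ are Schatten norms. The symbols $\lesssim$ and $\asymp$ hide constants. $O_*(x)$ means $O(N^{C\epsilon}x)$, where $\epsilon>0$ is chosen small after all other exponents. "W.o.p." means with probability at least $1-N^{-D}$ for every fixed $D$ and all large $N$. All estimates are uniform over matrices satisfying the assumptions with the same constants.

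---

### A. Ramifications of Assumptions 1–3

*1) Assumption 1 (Soft edge):* We have $-1/s(\omega)=\omega-a+\int(x-\omega)^{-1}\nu(dx)$, where $a$ is real and $\nu$ is a positive measure of bounded mass on $[\lambda_N(A),\lambda_1(A)]$. The equation $z_n'(\omega_*)=0$ reads $(1-p)\int(\omega_*-x)^{-2}\nu(dx)=p$. Hence $\omega_*$ is bounded. For real $\omega$ with $|\omega-\omega_*|\le r$,

$$-s\asymp s'\asymp z_n''\asymp1,\qquad z_m'=z_n'+\frac{m-n}{N}\,\frac{s'}{s^2}.\tag{2}$$

Since the critical point is simple, every $z\in\mathbb C^+$ near $E_+$ equals $z_n(\omega)$ for some $\omega\in\mathbb C^+$ near $\omega_*$. The function $g(z)=g_n(\omega)$ is analytic in $\sqrt{z-E_+}$, and

$$g(z)=g_n(\omega_*)+\sigma\sqrt{z-E_+}+O(|z-E_+|),\qquad \operatorname{Im}g\asymp\operatorname{Im}\omega\asymp\operatorname{Im}\sqrt{z-E_+}.\tag{3}$$

This $g$ is the Stieltjes transform that free probability predicts for $A_{SS}$.

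*2) Assumptions 2 and 3 (Incoherence and mixing):* These involve the resolvent only at a fixed distance from the spectrum of $A$, so they need no information about individual eigenvalues. Assumption 3 excludes block structure, and for $\beta=2$ it excludes a hidden real structure.

### B. Incremental Deletion

Start from $S_N=\{1,\dots,N\}$, and obtain $S_{m-1}$ from $S_m$ by deleting a uniformly random index $l$. Then $S_n$ is distributed as $S$. Let $H_m=A_{S_mS_m}$. By the matrix inversion lemma, a deletion replaces a resolvent $G$ by

$$G-\frac{Ge_le_l^TG}{G_{ll}}.\tag{4}$$

The mean change is approximately $-G^2/(mg_m)$. It is cancelled by moving the spectral parameter through $\Delta z=z_{m-1}-z_m=1/(mg_m)$. We therefore fix $\omega\in\mathbb C^+$ with $|\omega-\omega_*|\le r/2$ and study

$$G=(H_m-z_m(\omega))^{-1},\qquad \tau=\frac1m\operatorname{tr}G,\qquad g=g_m(\omega).$$

As long as $\eta=\operatorname{Im}z_m(\omega)$ is positive, put

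$$y=\frac{\operatorname{Im}g}{\eta},\qquad \Psi^2=\frac{y}{m|g|^2},\qquad K=N\eta\operatorname{Im}g.\tag{5}$$

For an $m\times m$ matrix $Y$, let $\operatorname{sd}(Y)^2=\min_c m^{-1}\sum_k|Y_{kk}-c|^2$.

**Proposition 1** *Let $0<\delta\le c_0$, $\epsilon>0$, $n\le m\le N$ and $K\ge N^\delta$. Then w.o.p., for all $i,j$ and every product $L$ of $G$,*
$$|G_{ij}-g\delta_{ij}|\le N^\epsilon\Psi,\quad |\tau-g|\le\frac{N^\epsilon}{N\eta},\quad \operatorname{sd}(G^2)\le\frac{N^\epsilon\Psi}{\eta},\quad [L]\le N^{-\delta/8}y.$$

*Proof:* See Appendix II. ∎

**Proposition 2** *For every $\epsilon>0$, w.o.p. $\lambda_1(A_{SS})\le E_++N^{-2/3+\epsilon}$.*

*Proof:* See Appendix III. ∎

Write $x\cdot x'=\sum_kx(k)x'(k)$, and define the quartic form

$$\mathcal Q(x^1,x^2,x^3,x^4)=m\sum_k\prod_{j=1}^4x^j(k)-(x^1\!\cdot x^2)(x^3\!\cdot x^4)-(x^1\!\cdot x^4)(x^2\!\cdot x^3)-\Big(\frac2\beta-1\Big)(x^1\!\cdot x^3)(x^2\!\cdot x^4).$$

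It measures the deviation from Wick's formula. Choose $B^1,B^3\in\{G,G^\dagger\}$ and $B^2,B^4\in\{G^T,\bar G\}$, and set

$$x^j_a=y^{-1/2}B^{j\circ}e_a,\qquad X(a_1,\dots,a_4)=\mathcal Q(x^1_{a_1},\dots,x^4_{a_4}).\tag{6}$$

**Proposition 3** *Let $\delta=c_0/50$, $m=n$ and $z_n(\omega)=E_++iN^{-2/3+\delta}$. Then $\mathbf E\,n^{-4}\sum_a|X(a)|^2\le N^{-c_0/3}$ for large $N$.*

*Proof:* See Appendix IV. ∎

The exponent $c_0/3$ is much larger than $\delta$. This margin lets us pass below the eigenvalue spacing.

### C. Exchanging Deletions for Gaussian Noise

We now prove Theorem 1. Let $A_t=A+\sqrt t\,W$, where $W$ is an independent GOE or GUE matrix, according to $\beta$, with off-diagonal variance $1/N$. Throughout, $t\le N^{-1/4}$ and $|m-n|\le N^{3/4}$. Let $E(m,t)$ be the local minimum value near $\omega_*$ of
$$\omega\mapsto\omega-ts(\omega)+\frac{1-m/N}{s(\omega)}.$$
Let $s_*$ be the value of $s$ at the minimizer, and let $g_*=Ns_*/m$. Differentiating at the minimizer gives

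$$\partial_tE=-s_*,\qquad E(m-1,t)-E(m,t)=\frac1{mg_*}+O(N^{-2}).\tag{7}$$

By Lemma 3 in Appendix I, Propositions 1–3 apply conditionally on $A_t$, with final size $m$ and smaller values of $r$ and $c_0$. We use these smaller values from now on. Let $H=(A_t)_{S_mS_m}$, $G(z)=(H-z)^{-1}$ and $\tau(z)=m^{-1}\operatorname{tr}G(z)$.

*1) Bounds below the eigenvalue spacing:* Suppose $|z-E(m,t)|\le3N^{-2/3+\epsilon}$ and $|\operatorname{Im}z|\ge N^{-2/3-\epsilon}/3$. Apply Proposition 1 at $z_0=E(m,t)+iN^{-2/3+\epsilon}$. For real $x$ we have $|x-z|\gtrsim N^{-2\epsilon}|x-z_0|$. The spectral theorem then gives, w.o.p.,

$$G_{ll}(z)-g_*=O_*(N^{-1/3}),\qquad \|G(z)\|_2=O_*(N^{2/3}).\tag{8}$$

By Cauchy's formula, each $z$-derivative costs a factor $O_*(N^{2/3})$ on a slightly smaller region.

*2) Covariance of the diagonal:* Define
$$\operatorname{cov}(Y,Y')=\frac1m\sum_kY_{kk}Y'_{kk}-\frac{\operatorname{tr}Y\operatorname{tr}Y'}{m^2}.$$
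We claim that for $z,w$ in the above region and $\delta=c_0/50$,

$$\mathbf E\Big|\operatorname{cov}(G(z),G(w))-\frac{2}{\beta m^2}\operatorname{tr}G(z)G(w)\Big|=O_*(N^{-2/3-\delta/4}).\tag{9}$$

Let $\kappa=N^{-2/3+\delta}$, and let $z_1$ be the point of Proposition 3 for $A_t$. At $z_1$ we have $y\asymp\kappa^{-1/2}$ and $\Psi\asymp N^{-1/3-\delta/4}$. With $G_1=G(z_1)$ and $Z=(z-z_1)^2G(z)$,
$$G(z)=G_1+(z-z_1)G_1^2+G_1ZG_1,\qquad \|Z\|_2=O_*(\kappa^2N^{2/3}).$$

Put $Y=G_1^\circ ZG_1^\circ$. Then $\|G_1ZG_1-Y\|_2\lesssim\|Z\|_2/\kappa=O_*(N^\delta)$. Together with Proposition 1, this gives
$$\operatorname{sd}(G(z)-Y)=O_*(N^{-1/3-\delta/4}),\qquad \|G(z)-Y\|_2=O_*(N^{2/3-\delta/4}).$$
By (8) and the Cauchy–Schwarz inequality, we may replace $G(z)$ by $Y$ in (9). Likewise we replace $G(w)$ by the corresponding $Y'=G_1^\circ Z'G_1^\circ$.

Take $B^1=B^3=G_1$ and $B^2=B^4=G_1^T$ in (6). Since $Y'$ is symmetric when $\beta=1$, we have the identity
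$$m^2\operatorname{cov}(Y,Y')=\frac2\beta\operatorname{tr}YY'+y^2\sum_aZ_{a_1a_2}Z'_{a_3a_4}X(a).$$
By Proposition 3, the last term divided by $m^2$ has mean modulus $O_*(\kappa^3N^{4/3-c_0/6})$. This is $O_*(N^{-2/3-\delta})$, which proves (9).

*3) The observable:* Let $f\ge0$ be smooth, zero near $-\infty$ and constant near $+\infty$. To prove the theorem it suffices to show that, for every such $f$, the Laplace functional
$$\mathbf E\exp\Big(-\sum_if\big((\sigma n)^{2/3}(\lambda_i(H)-E(m,t))\big)\Big)$$
at $(m,t)=(n,0)$ converges to that of the Airy$_\beta$ process.

By Proposition 2, we may cut the summand off smoothly at distance $N^{-2/3+\epsilon}$ above $E(m,t)$. We then apply the Helffer–Sjöstrand formula with an almost analytic extension of high order, and discard the strip $|\operatorname{Im}\zeta|<N^{-2/3-\epsilon}$. Up to $o(1)$, the sum becomes the real quantity
$$\mathcal X=\int\phi(\zeta)\operatorname{tr}G(E(m,t)+\zeta)\,d^2\zeta,\qquad \int|\phi|=O_*(N^{-2/3}).$$
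Here $\phi$ does not depend on $(m,t)$, and it is supported where (8) and the derivative bounds hold.

Let $F$ be bounded with bounded derivatives and equal to $e^{-x}$ on $[-1,\infty)$. Set $\Phi(m,t)=\mathbf EF(\mathcal X)$.

*4) One deletion:* By (4), a deletion changes $\operatorname{tr}G$ by $-\partial_z\log G_{ll}$. Expand this using (7) and (8), with primes denoting $z$-derivatives. The change in $\mathcal X$ is
$$\int\phi\left[-\frac{G_{ll}'-\tau'}{g_*}+\frac{\partial_z(G_{ll}-g_*)^2}{2g_*^2}+\frac{\tau''-2G_{ll}''}{2mg_*^2}\right]+O_*(N^{-1}).$$
The first term contributes $O_*(N^{-1/3})$ and has zero mean over $l$. The other two contribute $O_*(N^{-2/3})$.

Expand $F$ to second order, average over $l$, and apply (9) with Cauchy's formula. We obtain

$$\Phi(m-1,t)-\Phi(m,t)=\frac{\mathbf E\,\mathcal G}{2g_*^2}+O_*(N^{-2/3-\delta/4}),\tag{10}$$

where $\mathcal G$, which is $O_*(N^{-2/3})$ w.o.p., is given by
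$$\mathcal G=F'(\mathcal X)\int\phi\,\partial_z\Big[(\tau-g_*)^2+\Big(\frac2\beta-1\Big)\frac{\tau'}m\Big]+F''(\mathcal X)\iint\phi\,\phi\;\partial_z\partial_w\frac{2\operatorname{tr}G(z)G(w)}{\beta m^2}.$$

*5) Gaussian noise:* We have $\mathbf E\,WYW=N^{-1}[(\operatorname{tr}Y)I+(2/\beta-1)Y^T]$. Itô's formula and (7) therefore give exactly
$$\partial_t\Phi(m,t)=\frac{m^2}{2N}\,\mathbf E\,\mathcal G.$$
Put $\mu=Ns(\omega_*)^2$. Since $s_*=s(\omega_*)+O(N^{-1/4})$, comparison with (10) yields

$$\partial_t\Phi(m,t)=\mu\,[\Phi(m-1,t)-\Phi(m,t)]+O_*(N^{1/3-\delta/4}).\tag{11}$$

Let $T=N^{-1/3+\epsilon}$ and $m_1=n+\lfloor\mu T\rfloor$, and let $\mathsf P_u$ be a Poisson process of rate $\mu$. Integrating the $u$-derivative of $\mathbf E\,\Phi(m_1-\mathsf P_u,T-u)$ and using (11), we find
$$\Phi(m_1,T)=\mathbf E\,\Phi(m_1-\mathsf P_T,0)+O_*(N^{-\delta/4}).$$
W.o.p. $|m_1-\mathsf P_T-n|=O_*(N^{1/3})$. By (10), each unit change in $m$ alters $\Phi$ by $O_*(N^{-2/3})$. Hence $\Phi(n,0)=\Phi(m_1,T)+o(1)$.

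Appendix V shows that $\Phi(m_1,T)$ converges to the Airy$_\beta$ Laplace functional. This proves Theorem 1. ∎

## III. CDMA WITH DETERMINISTIC SIGNATURES

### A. System Model

Let the columns of the $M\times N$ matrix $U$ form a codebook with $UU^\dagger=I_M$. The received signal is
$$\mathbf r=\mathsf H\,U_S\,\mathbf b+\mathbf n,$$
where

- $U_S$ contains the $n$ codes in use, chosen uniformly at random;
- $\mathsf H$ is the $M\times M$ channel matrix, which is held fixed;
- $\mathbf b$ contains uncorrelated unit-power symbols, and $\mathbf n$ is white noise.

The nonzero eigenvalues of the signal correlation matrix $\mathsf HU_SU_S^\dagger\mathsf H^\dagger$ are those of $A_{SS}$, where $A=U^\dagger\mathsf H^\dagger\mathsf HU$. For $\mathsf H=I$, the matrix $A$ is the projection $\Pi=U^\dagger U$.

### B. Asymptotic Frame Bounds

Put $\alpha=M/N$ and
$$E_\pm=\big(\sqrt{p(1-\alpha)}\pm\sqrt{\alpha(1-p)}\big)^2,\qquad \sigma_\pm=\frac{\sqrt{E_+-E_-}}{2pE_\pm(1-E_\pm)}.$$

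**Theorem 2** *Let $p,\alpha\in[c,1-c]$. Suppose that $\max_{i,j}|\Pi_{ij}-\alpha\delta_{ij}|\le N^{-1/2+o(1)}$ and*
$$\min_{a}\|\Pi^\circ\odot\bar\Pi^\circ-a\mathbf 1\mathbf 1^T\|_4\le N^{-c}.$$
*Suppose also that either $\Pi$ is real ($\beta=1$) or $\|\Pi^\circ\odot\Pi^\circ\|_4\le N^{-c}$ ($\beta=2$). Then:*

- *if $p+\alpha\le1-c$, the variable $(\sigma_+n)^{2/3}(\lambda_{\max}(U_S^\dagger U_S)-E_+)$ converges in distribution to the Tracy–Widom law of index $\beta$;*
- *if $p\le\alpha-c$, so does $(\sigma_-n)^{2/3}(E_--\lambda_{\min}(U_S^\dagger U_S))$.*

*In both cases any fixed number of extreme eigenvalues converge jointly.*

*Proof:* We have $(\Pi-\omega)^{-1}=-\omega^{-1}I+\Pi/(\omega(1-\omega))$, and
$$z_n(\omega)=p\omega+(1-p)\alpha+\frac{(1-p)\alpha(1-\alpha)}{\omega-1+\alpha}.$$
The critical point is $\omega_*=1-\alpha+\sqrt{(1-p)\alpha(1-\alpha)/p}$. It exceeds 1 exactly when $p+\alpha<1$, which gives Assumption 1. The formula for the resolvent gives Assumptions 2 and 3.

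Substitution yields $z_n(\omega_*)=E_+$ and $s(\omega_*)^2=p(1-p)/(E_+(1-E_+))$, and hence $\sigma=\sigma_+$. Theorem 1 gives the first claim. The second follows by replacing $\Pi$ with $I-\Pi$. ∎

Three remarks are in order.

- The centering, scale and limit law agree to leading order with those for Haar signatures [10].
- The second claim describes the worst-case noise enhancement $1/\lambda_{\min}$ of the decorrelating receiver.
- It matters that $n$ is fixed. If codes are used independently with a fixed probability, the theorem applies conditionally on their number. The edge itself then has Gaussian fluctuations of the larger order $N^{-1/2}$.

### C. Examples

*1) Equiangular frames and Hadamard matrices:* For a real equiangular tight frame, $\Pi_{ii}=\alpha$ and $\Pi_{ij}^2=\alpha(1-\alpha)/(N-1)$ for $i\ne j$. The minimum in Theorem 2 is then $O(N^{-3/4})$. So the theorem holds with $\beta=1$ for every sequence of such frames with $\alpha\in[c,1-c]$, including those built from Paley conference matrices. The same computation covers $\Pi=(I+\mathcal H/\sqrt N)/2$ for any symmetric Hadamard matrix $\mathcal H$.

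*2) Multi-carrier CDMA:* Let $U$ be the $N\times N$ Walsh–Hadamard or Fourier matrix. Let $\mathsf H$ be a fixed realization of a diagonal channel with bounded i.i.d. power gains $h_k$.

The resolvent of $A$ is a convolution operator with symbol $(h_k-\omega)^{-1}$. Its diagonal is constant, and Hoeffding's inequality gives Assumption 2 almost surely.

The products are also convolution operators. Their eigenvalues have the form $N^{-1}\sum_k\varphi_k\varphi'_{j\pm k}$, where $\varphi$ and $\varphi'$ are the centered symbol or its conjugate. By McDiarmid's inequality these are $O(N^{-1/2}\log N)$, apart from the eigenvalue of a matched product on the vector $\mathbf 1$. This gives Assumption 3. In both checks, uniformity in $\omega$ follows by a net.

Thus, for almost every channel realization satisfying Assumption 1, Theorem 1 holds with $\beta=1$ for Walsh–Hadamard codes and with $\beta=2$ for Fourier codes. Assumption 1 holds almost surely for every fixed $p$ if the gains are uniform on $[0,1]$, because $s'/s^2$ is then unbounded near 1. It also holds for Bernoulli($\alpha$) gains with $p+\alpha<1$, which is the case of random rectangular submatrices of the Fourier or Walsh–Hadamard matrix.

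## IV. CONCLUSIONS

Selecting a random subset of a fixed incoherent codebook reproduces the Haar model at a soft edge, down to the joint law of individual eigenvalues. The reason is that deletions make the relevant eigenvectors satisfy Wick's formula, after which they act on the spectrum as Gaussian noise does.

The theorem does not cover hard edges, such as the case $n=M$. Nor does it cover complex frames for which $\Pi^\circ\odot\Pi^\circ$ is not small, such as those built from Paley tournaments. The corresponding edge result for the multi-transmitter sums of [1] with deterministic codes is not addressed here.

## APPENDIX I

## AUXILIARY RESULTS

In the appendices, $\Delta$ denotes the increment from $m$ to $m-1$, and $\mathbf E_l$ is the average over the deleted index. By (1) and (5),

$$\eta_{m-1}=(1-\Psi_m^2)\eta_m,\qquad y\asymp N\Psi^2,\qquad 1\lesssim y\lesssim\frac1\eta,\tag{12}$$

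$$\Psi\lesssim\frac{\Psi}{\operatorname{Im}g}=\frac{\Psi}{\eta y}\asymp\frac1{N\eta\Psi}\asymp K^{-1/2}.\tag{13}$$

The quantities $\Psi$, $y$ and $1/\eta$ increase as $m$ decreases. If $K\ge N^\delta$ at some step, then $K\gtrsim N^\delta$ at all earlier steps, and $\sum\Psi^2\lesssim\log N$ over those steps.

**Lemma 1** *Let $x_m$ be an adapted process in a Euclidean space or in the Schatten-4 class. Let $|\cdot|_m$ be adapted seminorms, bounded by the norm, which decrease as $m$ decreases. Let $b_m$ be deterministic and increase as $m$ decreases, with $|x_N|_N\lesssim b_N$. Suppose that until a stopping time*
$$|\mathbf E_l\Delta x|_m\lesssim N^{-1}|x|_m+\Psi^2b,\qquad \|\Delta x-\mathbf E_l\Delta x\|\lesssim b,\qquad \mathbf E_l\|\Delta x-\mathbf E_l\Delta x\|^2\lesssim\Psi^2b^2.$$
*Then w.o.p. $|x_m|_m\le b_m\log^4N$ up to and including that time.*

*If $\eta_mb_m$ does not decrease as $m$ decreases, the conclusion persists when $(1+1/\log N)\Psi^2|x|_m$ is added to the bound on the mean.*

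*Proof:* Both spaces are 2-smooth [20]. In such spaces, a martingale with increments at most $a$ and total conditional variance at most $v$ exceeds $u$ in norm with probability at most $2\exp(-cu^2/(v+au))$ [21, Theorem 3.4]. So w.o.p. the martingale part of $x_m$ is at most $b_m\log^2N$.

The discrete Gronwall inequality finishes the proof. In the second case, (12) shows that the amplification from step $j$ to step $m$ is $O(\eta_j/\eta_m)$. ∎

**Lemma 2** ([18, Theorem 2.2], stated at the right edge; see [19] for general $\beta\ge1$) *Let $V$ be a deterministic real diagonal $m\times m$ matrix with $\|V\|\le C$ and Stieltjes transform $s_V$. Let $\eta_*=m^{-\varphi}$ with $0<\varphi<2/3$. Suppose that $\lambda_1(V)\le E_0+\eta_*$, and that for $\kappa=|E-E_0|\le c$ and $\eta_*\le\eta\le c$,*
$$\operatorname{Im}s_V(E+i\eta)\asymp\begin{cases}\sqrt{\kappa+\eta},&E\le E_0,\\ \eta/\sqrt{\kappa+\eta},&E\ge E_0.\end{cases}$$
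*Let $m^a\sqrt{\eta_*}\le t\le m^{-a}$ for a fixed $a>0$, and let $\xi>\lambda_1(V)$ solve $ts_V'(\xi)=1$. Let $W$ be GOE or GUE with off-diagonal variance $1/m$. Then any fixed number of the top points*
$$\Big(\frac{2}{t^3|s_V''(\xi)|}\Big)^{1/3}m^{2/3}\big(\lambda_i(V+\sqrt t\,W)-\xi+ts_V(\xi)\big)$$
*converge jointly to those of the Airy$_\beta$ process.*

**Lemma 3** *Let $t\le N^{-1/4}$ and $|m-n|\le N^{3/4}$. For each $\epsilon>0$, w.o.p. $A_t$ satisfies Assumptions 1–3 with $m$, $r/4$ and $c_0/2$ in place of $n$, $r$ and $c_0$. Its edge, and the value of its function $g_m$ at its critical point, are within $O_*(N^{-1})$ of $E(m,t)$ and $g_*$.*

*Proof:* For $|\omega-\omega_*|\le r/2$, define $s_t$ by the contraction equation $s_t(\omega)=s(\omega+ts_t(\omega))$. Let $Q=(A_t-\omega)^{-1}$.

The convex event $\|W\|\le3$ fails with exponentially small probability. On it, $Q$ is bounded and $O(\sqrt t)$-Lipschitz in $W$. By Gaussian concentration, w.o.p. its entries fluctuate by $O_*(\sqrt{t/N})$ and its normalized trace by $O_*(N^{-1})$.

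For $|\operatorname{Im}\omega|\ge1/N$, Gaussian integration by parts gives
$$\big(A-\omega-t\,\mathbf EN^{-1}\operatorname{tr}Q\big)\mathbf EQ=I+O_*(t/N)$$
in spectral norm. Hence, w.o.p.,
$$N^{-1}\operatorname{tr}Q=s_t+O_*(N^{-1}),\qquad Q_{ij}=(A-\omega-ts_t)^{-1}_{ij}+O_*(\sqrt{t/N}).$$
A net and continuity extend these bounds to the whole disc.

The second bound gives Assumption 2. It changes each product by $O_*(\sqrt t)$ in $\|\cdot\|_2$, which gives Assumption 3. The remaining claims follow from the first bound, the substitution $\omega\mapsto\omega+ts_t(\omega)$, and the simplicity of the critical point. ∎

## APPENDIX II

## PROOF OF PROPOSITION 1

Put $q=N^\epsilon$, $\vartheta=N^{-\delta/2}$ and $\chi=N^{-\delta/8}$, so that the quantities in (13) are $O(\vartheta)$. Let $d_k=G_{kk}-g$, $w_k=(G^2)_{kk}$ and $\mathsf M=G^\circ\odot\bar G^\circ$. Stop the deletions when one of the following fails:

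- (a) $[L]\le\chi y$ for every product $L$;
- (b) every row and column of $\mathsf M$ has norm at most $q^3\sqrt N\Psi^2$;
- (c) $\|d\|\le q^4\sqrt N\Psi$;
- (d) $|G_{ij}-g\delta_{ij}|\le q^8\Psi$ for all $i,j$;
- (e) $\min_c\|w-c\mathbf 1\|\le q^{20}\sqrt N\Psi/\eta$;
- (f) $|\operatorname{tr}G-Ns|\le q^{30}/\eta$.

At $m=N$, the assumptions and Cauchy's formula give (a) with bound $N^{-c_0}$, and (b)–(f) with $O(q^2)$ in place of each power of $q$. We use Lemma 1 to improve every bound up to the stopping time. The process then w.o.p. does not stop, and the proposition follows because $\epsilon$ is arbitrary.

By (d) and the identity $GG^\dagger=(G-G^\dagger)/(2i\eta)$, every row and column of $G$ has squared norm $(1+O_*(\vartheta))y$. Also $|G_{kk}|\asymp1$. The Schur test gives $\|L\|\lesssim y$. So (a) provides a decomposition

$$L=c\mathbf 1\mathbf 1^T+L',\qquad |c|\lesssim y/N,\qquad \|L'\|_4\le\chi y,\tag{14}$$

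with $c=0$ for unmatched products.

### A. One Step

Let $T^l=G^\circ e_le_l^TG^\circ/G_{ll}$, regarded as a function of $z$. By (4), for $i,j\ne l$,

$$\Delta G_{ij}=\Delta z\,(G^2)_{ij}-T^l_{ij}+\mathcal E^0_{ij},\tag{15}$$

where $\mathcal E^0=[G(z+\Delta z)-G-\Delta z\,G^2]-[T^l(z+\Delta z)-T^l]$. We also use (15) to define the increment when $l\in\{i,j\}$. Such entries are then frozen. The seminorms in Lemma 1 ignore them, and so decrease with $m$.

We bound $\mathcal E^0$ by Cauchy's formula on two discs about $z$.

- On the disc of radius $\eta/2$, rows and columns of $G$ have squared norm $O(y)$. The Schwarz–Pick lemma gives $|G_{ll}|\asymp1$ there. Hence $|(G^2)_{ij}|\lesssim y$ and $\mathbf E_l|T^l_{ij}|\lesssim\Psi^2$.
- On the disc of radius $\Psi/y$, entries of $G$ move by $O(\Psi)$. Hence $|T^l_{ij}|\lesssim q^{16}\Psi^2$.

Since $|\Delta z|\asymp1/N$, we obtain

$$\mathbf E_l|\mathcal E^0_{ij}|\lesssim\vartheta\Psi^3,\quad |\mathcal E^0_{ij}|\lesssim q^{16}\Psi^3,\quad \mathbf E_l|\partial_z\mathcal E^0_{ij}|\lesssim\frac{\vartheta\Psi^3}\eta,\quad |\partial_z\mathcal E^0_{ij}|\lesssim q^{16}\Psi^2y.\tag{16}$$

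Now separate the diagonal of $G$ in (15), and use $\Delta g=g/(m-1)$. This gives

$$\Delta(G-gI)=G^\circ\xi G^\circ+\frac2m(G-gI)+\mathcal E,\qquad \xi=\Delta z\,I-\frac{e_le_l^T}{G_{ll}},\tag{17}$$

with $|\mathcal E_{ij}|=O_*(\Psi^3)$ and $\mathbf E_l|\mathcal E_{ij}|=O_*(\vartheta\Psi^3)$. The matrix $\mathbf E_l\xi$ is diagonal, with entries $d_k/(mgG_{kk})$.

### B. Bounds (a) and (b)

Let $L=B^\circ\odot B'^\circ$, and let $g_B$ be $g$ or $\bar g$ according to $B$. The bound $\|G\|\le1/\eta$ and (13) give two estimates.

- The rows of $G^\circ(\mathbf E_l\xi)G^\circ$ have norm $O_*(\vartheta\sqrt N\Psi^3)$.
- We have $\Delta B^\circ_{ij}=-B^\circ_{il}B^\circ_{lj}/g_B+U_{ij}$ for $i\ne j$, where $U$ has entries $O_*(\Psi^2)$ and rows of norm $O_*(\vartheta\sqrt N\Psi^2)$.

Multiplying the updates of $B$ and $B'$ therefore yields

$$\mathbf E_l\Delta L=\frac4mL+\frac{L^2}{mg_Bg_{B'}}+\mathcal R,\tag{18}$$

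where the rows of $\mathcal R$ have norm $O_*(\vartheta\sqrt N\Psi^4)$. In particular $\|\mathcal R\|_2=O_*(\vartheta\Psi^2y)$.

Up to entries of size $O_*(\Psi^4)$, the part of $\Delta L$ that depends on $l$ is

$$-\frac{1}{B_{ll}}\operatorname{diag}(B^\circ e_l)\,B'^\circ\operatorname{diag}(e_l^TB^\circ),\tag{19}$$

plus the same expression with $B$ and $B'$ exchanged.

*Bound (a).* The matrix (19) has spectral norm $O_*(\Psi^2/\eta)=O_*(\vartheta\Psi y)$ and Schatten-2 norm $O_*(\Psi y)$. Its Schatten-4 norm is thus $O_*(\vartheta^{1/2}\Psi y)$.

For a matched product, the row and column sums are diagonal entries of a matrix of the form $B^2$ or $BB^\dagger$, minus $B_{ii}B'_{ii}$. By (d) and (e), they are constant up to a root-mean-square error $O_*(\vartheta y)$. Squaring (14) then gives $[L^2]\le\chi^2y^2+O_*(\vartheta y^2)$. For an unmatched product this bound is immediate.

Lemma 1 applies with $b=N^{-\delta/5}y$ and improves (a).

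*Bound (b).* Let $\mathsf M_i$ be row $i$ of $\mathsf M$, and take $b=q^2\sqrt N\Psi^2$. By (14), row $i$ of $\mathsf M^2/m$ has norm
$$O\big(y^2N^{-3/2}+\chi y\|\mathsf M_i\|/N\big)=O(\Psi^2b).$$
Row $i$ of (19) has norm $O_*(\Psi b)$. Its mean square is at most a constant times
$$\frac1m\sum_{l,j}\mathsf M_{il}\mathsf M_{lj}\mathsf M_{ij}\lesssim\frac1N\Big(\frac{y^3}N+\chi y\|\mathsf M_i\|^2\Big)\lesssim\Psi^2b^2.$$
Lemma 1 improves (b) for rows. Columns are handled by transposition.

### C. Bounds (c) and (d)

For the rest of this appendix, let $L=G^\circ\odot G^{\circ T}$.

*Bound (c).* The diagonal of $G^\circ(\mathbf E_l\xi)G^\circ$ equals $Ld/(mg^2)$, up to entries $O_*(\Psi^4)$. By (14), (c) and (f), its norm is $O_*(\chi\sqrt N\Psi^3)$. By (b), the diagonal of $T^l$ has norm $O(q^3\sqrt N\Psi^2)$. Lemma 1 applies to (17) with $b=q^3\sqrt N\Psi$.

*Bound (d).* By (b), (c) and the Cauchy–Schwarz inequality,
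$$|(G^\circ(\mathbf E_l\xi)G^\circ)_{ij}|\lesssim q^7\Psi^3,\qquad \mathbf E_l|T^l_{ij}|^2\lesssim q^6\Psi^4.$$
Also $|T^l_{ij}|=O_*(\Psi^2)$. Lemma 1 applies to each entry with $b=q^7\Psi$.

### D. Bounds (e) and (f)

Let $\tau'=m^{-1}\operatorname{tr}G^2$. Then $|\tau'|\le\operatorname{Im}\tau/\eta=(1+O_*(\vartheta))y$.

*Bound (e).* Differentiate the diagonal of (15) in $z$, keeping $\Delta z$ fixed:
$$\Delta w_i=\sum_{k\ne i}\xi_{kk}\big[(G^2)_{ik}G_{ki}+G_{ik}(G^2)_{ki}\big]+2\Delta z\,G_{ii}w_i+\frac{L_{il}w_l}{G_{ll}^2}+\partial_z\mathcal E^0_{ii}.$$
Take $b=q^{16}\sqrt N\Psi/\eta$. Rows and columns of $G^2$ have norm $O(\sqrt y/\eta)$. By this, (d) and (16), the $l$-dependent part of $\Delta w$ has norm $O(\Psi b)$, and
$$\mathbf E_l\Delta w=\frac2mw+\frac{Lw}{mg^2}+O(\Psi^2b).$$

Write $w=\tau'\mathbf 1+\mathring w$, and note that $L\mathbf 1=w-(G_{ii}^2)_i$. Modulo multiples of $\mathbf 1$,
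$$Lw=\tau'\mathring w+L'\mathring w+O(q^8y\sqrt N\Psi).$$
The coefficient of $\|\mathring w\|$ in the mean increment is thus at most $(1+O_*(\chi))\Psi^2+2/m$. The second part of Lemma 1 improves (e).

*Bound (f).* By (4) and Taylor expansion,
$$\Delta\operatorname{tr}G=\frac{\tau'}g-\frac{w_l}{G_{ll}}+O\Big(\frac{\Psi^2}\eta\Big)=\frac{\tau'd_l}{g^2}-\frac{\mathring w_l}{g}+O\Big(|\mathring w_ld_l|+y|d_l|^2+\frac{\Psi^2}\eta\Big).$$
Take $b=q^{28}/\eta$. Since $\mathbf E_l\mathring w_l=0$, the mean increment has modulus at most
$$(1+O_*(\vartheta))\Psi^2|\operatorname{tr}G-Ns|+O(\Psi^2b).$$
The mean square is $O(\Psi^2b^2)$, and the increment is $O(y)=O(b)$. The second part of Lemma 1 improves (f). ∎

## APPENDIX III

## PROOF OF PROPOSITION 2

We construct a barrier that descends slightly more slowly than any eigenvalue above it. Fix a small $a>0$ and a small constant $c_1>0$. Put $u=(m-n)/N$ and
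$$\zeta_m=u+N^{-1/3+10a},\qquad \omega_m=\omega_*+\zeta_n-c_1u,\qquad b_m=z_m(\omega_m).$$
By (2), $z_m'(\omega_m)\asymp\zeta_m$. Hence the step $\iota=b_m-b_{m-1}$ is $O(1/N)$ and satisfies

$$\iota\le\frac1{m|g_m(\omega_m)|}-\frac{c\,\zeta_m}N.\tag{20}$$

Let $v=N^a(N\zeta_m)^{-1/2}$, which is $o(\zeta_m)$, and let $h_m=\zeta_mv$. At $z=z_m(\omega_m+iv)$ we have $\operatorname{Im}z\asymp|z-b_m|\asymp h_m$ and $K\asymp N^{2a}$. Proposition 1 gives, w.o.p.,

$$G_{ll}(z)=g_m(\omega_m)+O(v)\quad\text{for all }l\text{ and }m.\tag{21}$$

Let $D_m=(\operatorname{tr}(H_m-b_m)_+^2)^{1/2}$, so that $D_N=0$. Stop when (21) fails or $D_m>h_n$. Note that $h_n\le h_m$.

Let $\Lambda$ be the restriction of $H_m$ to its eigenvectors with eigenvalues above $b_m-h_m$. Before the stopping time, these eigenvalues lie within $h_m$ of $b_m$. Let $\varphi_l$ be the projection of $e_l$ onto their span. Then
$$\|\varphi_l\|^2\lesssim h_m\operatorname{Im}G_{ll}(z)\lesssim N^{2a-1}.$$
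Summing over $l$ shows that $\Lambda$ has dimension $O(N^{2a})$.

Let $x\ge b_m-h_m/2$. For $\lambda\le b_m-h_m$,
$$\frac1{x-\lambda}\le-\operatorname{Re}\frac1{\lambda-z}+C\operatorname{Im}\frac1{\lambda-z}.$$
The right side is nonnegative for $|\lambda-b_m|\le h_m$. So (21) gives
$$G_{ll}(x)\ge\varphi_l^\dagger(\Lambda-x)^{-1}\varphi_l-\gamma,\qquad \gamma=|g_m(\omega_m)|+Cv.$$

Deleting $l$ lowers the number of eigenvalues above $x$ by one exactly when $G_{ll}(x)>0$. Subtracting $\varphi_l\varphi_l^\dagger/\gamma$ from $\Lambda$ does so exactly when $\varphi_l^\dagger(\Lambda-x)^{-1}\varphi_l>\gamma$. Hence, for almost every such $x$, the matrix $H_{m-1}$ has no more eigenvalues above $x$ than $\Lambda-\varphi_l\varphi_l^\dagger/\gamma$ has.

Put $Y=\iota I-\varphi_l\varphi_l^\dagger/\gamma$, so that $\|Y\|_2\lesssim N^{2a-1}$. Since $\operatorname{tr}(\cdot)_+^2$ is the squared distance to the cone of negative semidefinite matrices,
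$$D_{m-1}^2\le\operatorname{tr}(\Lambda-b_m+Y)_+^2\le D_m^2+2\operatorname{tr}[(\Lambda-b_m)_+Y]+\|Y\|_2^2.$$
We have $\mathbf E_l\varphi_l\varphi_l^\dagger=I/m$. By (20), $\mathbf E_lY\le-c\zeta_nI/N$ with a smaller $c$.

Thus $D$ never increases by more than $O(N^{2a-1})$ in one step. While $D_m\ge h_n/2$, its increment is bounded above by a variable of modulus $O(N^{2a-1})$ whose mean is at most
$$-\frac{c\zeta_n}N+\frac{CN^{4a-2}}{h_n}\le-\frac{c\zeta_n}{2N}.$$
During such an excursion, $\exp(c'\zeta_nN^{1-4a}D_m)$ is a supermartingale for small $c'$. Since $\zeta_nN^{1-4a}h_n=N^{12a}$, the probability that $D$ ever exceeds $h_n$ before (21) fails is at most $N\exp(-cN^{12a})$.

Hence w.o.p. $\lambda_1(H_n)\le b_n+h_n\le E_++C\zeta_n^2$. As $a$ is arbitrary, this proves the claim. ∎

## APPENDIX IV

## PROOF OF PROPOSITION 3

Let $\kappa=N^{-2/3+\delta}$ and $u=(m-n)/N$. By (1) and (3), along the characteristic
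$$y\asymp(u+\sqrt\kappa)^{-1},\qquad K\asymp N\kappa(u+\sqrt\kappa),\qquad \Psi\lesssim N^{-1/3}.$$
Let $m_0=n+\lceil N^{5/6}\rceil$. We consider only $n\le m\le m_0$, and we stop if a bound of Proposition 1 fails. This event is negligible, since $X$ is always polynomially bounded.

The vectors $x^j_a$ have entries $O_*(N^{-1/2})$. On such vectors $\mathcal Q=O_*(1)$, and changing one coordinate by $O_*(N^{-1/2})$ changes $\mathcal Q$ by $O_*(1/N)$.

Call the four arguments of $X$ its *slots*. Let $\pi$ be a set of disjoint pairs of slots, possibly empty. Let $\|X\|_\pi^2$ be the average of $|X(a)|^2$ over all $a\in S_m^4$ with equal indices on each pair. For $j=0,1,2$, let $\mathcal N_j$ be the sum of $\|X\|_\pi^2$ over all $\pi$ with $j$ pairs and all choices of $B^1,\dots,B^4$. Put
$$\mathcal N=\sum_j\mathcal N_j,\qquad \mathcal L=\sum_jN^{-j\delta/8}\mathcal N_j.$$

### A. The Initial Value

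At $m_0$ we have $K\gtrsim N^{1/6}$, so Proposition 1 applies with exponent $c_0$. For a diagonal matrix $D$, the root mean square over $(a,b)$ of $x^i_a\cdot Dx^j_b$ is at most

$$\frac{\|D\|\,\|B^{i\circ}\|\,\|B^{j\circ}\|_2}{my}\lesssim\|D\|K^{-1/2}.\tag{22}$$

If $\pi$ has two unpaired slots, (22) bounds every term of $X$ by $O_*(K^{-1/2})$.

If $\pi$ consists of two pairs, (22) bounds the Wick terms whose pairing differs from $\pi$. Let $L_1,L_2$ be the products belonging to the two pairs. The remaining terms form the $(a,b)$ entry of
$$\frac m{y^2}L_1^T\Big(I-\frac{\mathbf 1\mathbf 1^T}m\Big)L_2.$$
The one exception is $\beta=2$ with $\pi=\{13,24\}$. There the middle factor is absent, and both products are unmatched. In either case the root mean square is at most $[L_1][L_2]/y^2\le N^{-c_0/4}$. Hence

$$\mathcal L_{m_0}=O_*(N^{-c_0/2}).\tag{23}$$

### B. One Step

Put $\vartheta=N^{-\delta/2}$. We show that for each $\pi$ with $j$ pairs,

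$$\mathbf E_l\Delta\|X\|_\pi^2\le O_*(\Psi^2)\Big(\vartheta\mathcal N+\sum_{\substack{i,i'\le j\\ i+i'<2j}}\sqrt{\mathcal N_i\mathcal N_{i'}}\Big)+O_*\Big(\frac1N+\Psi^3\Big).\tag{24}$$

We call a term *admissible* if it is bounded by the right side of (24).

Let $\hat G=(H_m-z_{m-1})^{-1}$, and let $\hat X$ be the array (6) built from $\hat G$, keeping $y=y_m$. Since $\hat G-G$ has entries $O(\Psi^2)$, we have $\hat X=X+O_*(\Psi)$. So $\hat X$ and $X$ are interchangeable in any term with a prefactor $O_*(\Psi^2)$.

For a slot with matrix $B$, let $\Delta z_B$ be $\Delta z$ or its conjugate accordingly, and define
$$P=\Delta z_B\,B^\circ,\qquad R=-e_le_l^T\hat B^\circ/\hat B_{ll}.$$
A matrix acts on a slot by replacing the column $\hat B^\circ e_a$ with $\hat B^\circ Pe_a$, and similarly for $R$.

Use $G=\hat G(I-\Delta z\,G)$ and (4). Removing the diagonals alters each column only by a relative error $O_*(1/N)$ and in at most two coordinates. Thus, entrywise,

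$$X_m=\hat X(I-P)^{\otimes4}+O_*(1/N),\qquad X_{m-1}=\Big(\frac{y_m}{y_{m-1}}\Big)^2\hat X(I+R)^{\otimes4}+O_*(1/N).\tag{25}$$

Averaging over $S_m$ in place of $S_{m-1}$ also costs $O_*(1/N)$. By (12), the normalization multiplies the squared norm by at most $1-4\Psi^2+O(\Psi^4)$.

Expand both squared norms in (25). Each factor $P$ or $R$ contributes $O_*(\Psi)$ entrywise, so terms of order three or more are admissible.

*1) Terms not depending on $l$:* Let a fixed matrix $J$ act on one slot.

- If the slot is unpaired, $\|\cdot\|_\pi$ is multiplied by at most $\|J\|$.
- If the slot is paired, the result is at most $\sqrt m\max_a\|Je_a\|$ times the norm in which that pair is broken.

For $J=P$, these two factors are $O(\vartheta\Psi)$ and $O(\Psi)$. Hence every second-order term in $P$ either gains $\vartheta$ or breaks a pair, and is admissible.

The first-order terms of the two expansions combine through
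$$\mathbf E_lR+P=\operatorname{diag}\Big(\Delta z_B-\frac1{m\hat B_{kk}}\Big)\hat B^\circ+\Delta z_B(B-\hat B)^\circ.$$
For this matrix the two factors are $O_*(\vartheta\Psi^2)$ and $O_*(\Psi^2)$. So the first-order terms are admissible too.

*2) Second-order terms in $R$:* Acting on slot $i$, the matrix $R$ moves the index $a_i$ to $l$ and multiplies by $-\hat B^{i\circ}_{la_i}/\hat B^i_{ll}$. A second-order term has two such moves, distributed between $\hat X$ and its conjugate. There are four cases.

(i) *The same unpaired slot moves in both factors.* Averaging $|\hat B^\circ_{la}|^2/|\hat B_{ll}|^2$ over $a$ gives $(1+O_*(\vartheta))\Psi^2$. Each unpaired slot thus contributes $\Psi^2\|X\|_\pi^2$, up to an admissible error.

(ii) *Both slots of a pair move in the same factor.* The kernel $|\hat B^\circ_{la}\hat B'^\circ_{la}|$ has row and column sums at most $(1+O_*(\vartheta))y$. By the Schur test, this term and its conjugate contribute at most $2\Psi^2\|X\|_\pi^2$, up to an admissible error.

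(iii) *Only paired slots move, and (ii) does not apply.* Each factor containing a move then has $j-1$ pairs. The Cauchy–Schwarz inequality shows that the term is admissible.

(iv) *An unpaired slot moves, and (i) does not apply.* Its index $a$ then occurs only in the coefficient $\hat B^\circ_{la}$ and in the opposite factor. Averaging over $a$ replaces the column in that factor by $m^{-1}\hat B^\circ(\hat B^\circ)^\dagger e_l$. Put $\hat\eta=\eta_{m-1}$. Since $\hat B\hat B^\dagger=\pm(\hat B-\hat B^\dagger)/(2i\hat\eta)$, this column equals
$$\pm\frac{\hat B^\circ e_l-(\hat B^\dagger)^\circ e_l}{2i\hat\eta m},$$
up to entries $O_*(\Psi/N)$ and one entry $O(\Psi^2)$. That error changes the array by $O_*(1/N)$. Both $\hat B$ and $\hat B^\dagger$ are allowed choices for this slot, and in both factors the indices still coincide only in pairs. The other coefficient is $O_*(\Psi)$. So the term is at most $O_*(\Psi/(N\eta))\mathcal N+O_*(1/N)$, which is admissible by (13).

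The number of unpaired slots plus twice the number of pairs is 4. Cases (i) and (ii) therefore contribute at most $4\Psi^2\|X\|_\pi^2$, which is cancelled by the normalization. This proves (24).

### C. Summation

With the weights in $\mathcal L$, (24) gives
$$\mathbf E_l\mathcal L_{m-1}\le(1+N^{-\delta/20}\Psi^2)\mathcal L_m+O_*(N^{-1}+\Psi^3).$$
There are $O(N^{5/6})$ steps, $\sum\Psi^2\lesssim\log N$, and $\Psi\lesssim N^{-1/3}$. Together with (23),
$$\mathbf E\,\mathcal N_0\le\mathbf E\,\mathcal L_n=O_*(N^{-c_0/2}+N^{-1/6})\le N^{-c_0/3}.\qquad∎$$

## APPENDIX V

## CONVERGENCE OF $\Phi(m_1,T)$

Condition on $V=A_{S_{m_1}S_{m_1}}$, which may be diagonalized because the Gaussian ensembles are invariant. The matrix to be studied is $V+\sqrt t\,W$, where $t=Tm_1/N$ and $W$ has off-diagonal variance $1/m_1$. Let $E_0=E(m_1,0)$, and let $g$ be the function in (3) for size $m_1$. Its constant $\sigma$ differs from that for size $n$ by $o(1)$.

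Take $\eta_*=N^{-2/3+\epsilon}$. By Proposition 2, w.o.p. $\lambda_1(V)\le E_0+\eta_*/2$. Proposition 1, a net and (3) give the bounds of Lemma 2 on $\operatorname{Im}s_V$ when $E-E_0\le\eta$. When $\kappa=E-E_0>\eta$, all eigenvalues are at distance at least $\kappa/2$ from $E$. Then
$$\frac{\operatorname{Im}s_V(E+i\eta)}\eta\asymp\frac{\operatorname{Im}s_V(E+i\kappa)}\kappa,$$
which gives the remaining case. So Lemma 2 applies w.o.p., and it remains to identify its centering and scale.

The function $\xi-tg(\xi)$ has a local minimum at a point $\xi_0$ with $\xi_0-E_0\asymp T^2$. Substituting $\xi=z_{m_1}(\omega)$ shows that the minimum value is $E(m_1,T)$. By (3),
$$\frac2{t^3|g''(\xi_0)|}=\sigma^2(1+o(1)).$$

Consider the circle about $\xi_0$ of radius $(\xi_0-E_0)/2$. On and inside it, $|s_V'|+|g'|\lesssim1/T$. Let $\eta_c=N^{\epsilon/10}\sqrt{T/N}$. Use Proposition 1 where $|\operatorname{Im}z|\ge\eta_c$, and the derivative bound elsewhere. On the circle this gives
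$$|s_V-g|\lesssim\frac{N^{\epsilon/5}}{N\max(|\operatorname{Im}z|,\eta_c)}.$$
By Cauchy's formula, $|s_V-g|\le N^{\epsilon/4}/(NT^2)$ on the concentric disc of half the radius.

Since $NT^3=N^{3\epsilon}$, it follows that
$$\xi=\xi_0+o(T^2),\qquad s_V''(\xi)=g''(\xi_0)(1+o(1)),\qquad \xi-ts_V(\xi)=E(m_1,T)+o(N^{-2/3}).$$
By Lemma 2, the points $(\sigma n)^{2/3}(\lambda_i-E(m_1,T))$ converge to the Airy$_\beta$ process. Hence $\Phi(m_1,T)$ converges to its Laplace functional. ∎

## REFERENCES

[1] M. J. M. Peacock, I. B. Collings and M. L. Honig, "Eigenvalue distributions of sums and products of large random matrices via incremental matrix expansions," arXiv, Nov. 2005.

[2] M. Debbah, W. Hachem, P. Loubaton and M. de Courville, "MMSE analysis of certain large isometric random precoded systems," *IEEE Trans. Inf. Theory*, 2003.

[3] A. M. Tulino, G. Caire, S. Shamai and S. Verdú, "Capacity of channels with frequency-selective and time-selective fading," *IEEE Trans. Inf. Theory*, 2010.

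[4] B. Farrell, "Limiting empirical singular value distribution of restrictions of discrete Fourier transform matrices," *J. Fourier Anal. Appl.*, 2011.

[5] G. W. Anderson and B. Farrell, "Asymptotically liberating sequences of random unitary matrices," *Adv. Math.*, 2014.

[6] M. Magsino, D. G. Mixon and H. Parshall, "Kesten–McKay law for random subensembles of Paley equiangular tight frames," *Constr. Approx.*, 2021.

[7] D. Kunisky, "Generic MANOVA limit theorems for products of projections," arXiv:2301.09543.

[8] M. Haikin, R. Zamir and M. Gavish, "Random subsets of structured deterministic frames have MANOVA spectra," *Proc. Natl. Acad. Sci.*, 2017.

[9] M. Haikin, M. Gavish, D. G. Mixon and R. Zamir, "Asymptotic frame theory for analog coding," arXiv:2108.12618.

[10] I. M. Johnstone, "Multivariate analysis and Jacobi ensembles: largest eigenvalue, Tracy–Widom limits and rates of convergence," *Ann. Statist.*, 2008.

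[11] H. C. Ji and J. Park, "Tracy–Widom limit for free sum of random matrices," arXiv:2110.05147.

[12] J. Huang, T. McKenzie and H.-T. Yau, "Ramanujan property and edge universality of random regular graphs," arXiv:2412.20263.

[13] J. Huang and B. Landon, "Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general β and potentials," *Probab. Theory Relat. Fields*, 2019.

[14] P. von Soosten and S. Warzel, "Random characteristics for Wigner matrices," *Electron. Commun. Probab.*, 2019.

[15] P. Bourgade and J. Huang, "Loop equations characterize random matrix statistics," arXiv:2607.07617.

[16] Y. He, J. Huang and X. Wang, "Bulk universality of random regular graphs," arXiv:2610.08127.

[17] P. Bourgade and H.-T. Yau, "The eigenvector moment flow and local quantum unique ergodicity," *Commun. Math. Phys.*, 2017.

[18] B. Landon and H.-T. Yau, "Edge statistics of Dyson Brownian motion," arXiv:1712.03881.

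[19] A. Adhikari and J. Huang, "Dyson Brownian motion for general β and potential at the edge," *Probab. Theory Relat. Fields*, 2020.

[20] K. Ball, E. A. Carlen and E. H. Lieb, "Sharp uniform convexity and smoothness inequalities for trace norms," *Invent. Math.*, 1994.

[21] I. Pinelis, "Optimum bounds for the distributions of martingales in Banach spaces," *Ann. Probab.*, 1994.
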